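\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Kth}{K_\theta}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\def\beginpf{\noindent {\bf Proof.} \ }

\title[On Schatten class embeddings of model spaces]
{On Schatten class embeddings of model spaces \\
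and two-weight Cauchy transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy
\noindent
{\small {\bf Abstract.}
For {\it every} inner function $\theta$ and {\it every} $p\in(0,\infty)$ we
describe the measures $\mu$ on the closed disk for which the embedding of the
model space $\Kth$ into $L^2(\mu)$ lies in the Schatten--von Neumann class
$\gS_p$. For $p\ne2$, earlier descriptions were confined to special inner
functions, chiefly the one-component ones. Clark's operator turns the embedding
into a Cauchy transform between two $L^2$ spaces, and we solve the problem for
this transform with two arbitrary measures in the plane. The two-weight Hilbert
transform is a particular case. The criterion involves only local Muckenhoupt
constants, although these are known not to control boundedness. For $p\ge2$ it
amounts to the convergence of an explicit series.}

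\bigskip

\section{Introduction}

Fix a nonconstant inner function $\theta$ in the unit disk, and let
$\Kth=H^2\ominus\theta H^2$ be its model space. A finite positive measure $\mu$
on the closed disk gives rise to the embedding
$$
J:\Kth\to L^2(\mu),\qquad Jf=f.
$$
On the circle $\T$ the values of $f$ are its radial limits. Their existence
$\mu$-a.e.\ is part of the requirement that $J$ be defined. By a theorem of
Aleksandrov \cite{al}, they exist as soon as the embedding is bounded on the
continuous functions from $\Kth$.

The problem which we solve is to decide when $J\in\gS_p$, $0<p<\infty$. For the
whole space $H^2$ the answer may be found in Luecking's paper \cite{lu}, and for
the Paley--Wiener space it is due to Parfenov \cite{parf}. Baranov \cite{bar}
obtained necessary conditions and sufficient conditions for general $\theta$,
which give a criterion when $\theta$ is one-component, i.e., has a connected
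sublevel set. Aleman, Lyubarskii, Malinnikova and Perfekt \cite{almp} reduced
the one-component case to a Hardy--Smirnov space in a larger domain. They also
showed that the resulting criterion for composition operators fails for general
$\theta$. As far as we know, a criterion valid for all $\theta$ has been
available only for $p=2$, where $\|J\|_{\gS_2}^2$ is the integral of the
reproducing kernel over the diagonal.

The question of boundedness of $J$ goes back to Cohn \cite{cohn}. Nazarov and
Volberg \cite{nv} reduced it, by means of Clark measures, to a two-weight
inequality, and proved that conditions of Muckenhoupt type are not sufficient.
After the two-weight theorem for the Hilbert transform \cite{lssu,la}, bounded
and compact embeddings were described by Lacey, Sawyer, Shen, Uriarte-Tuero and
Wick \cite{lssuw}. Their conditions require testing the singular integral
itself.

One motivation for the problem is the work of Amosov, Baranov and Kapustin \cite{abk}. They
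write a function of a rank-one perturbation of the shift in Clark's model. The
increment of the function becomes an integral operator with a divided difference
as its kernel, which they recognize as the adjoint of an embedding. Parfenov's
theorem then expresses its $\gS_p$-norm through the masses of a measure. We also use
Clark's model, to pass from the embedding to an integral operator,
and obtain a theorem of Parfenov's type for all $\theta$. The advantage of the
integral operator is that both measures can be cut into pieces without leaving
the class of operators under study.
\medskip

It is natural to work in a wider setting. Let $\sigma$ and $\nu$ be locally
finite positive Borel measures on $\C$. A bounded operator
$\cC:L^2(\sigma)\to L^2(\nu)$ is said to {\it have the Cauchy kernel} if
$$
(\cC f,g)=\iint\frac{f(x)\overline{g(z)}}{x-z}\,d\sigma(x)\,d\nu(z)
$$
whenever $f$ and $g$ vanish outside disjoint compact sets. Measures on a line
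give the two-weight Hilbert transform, and discrete measures give weighted Cauchy
matrices.

We need three definitions. Write $D(w,r)$ for an open disk, and put
$$
M(\sigma,\nu)=\sup_{w\in\C,\ r>0}\ \sigma(D(w,r))
\int_{|z-w|\ge2r}\frac{d\nu(z)}{|z-w|^2}.
$$
This is a Muckenhoupt constant with a hole, as in \cite{hy}.

(i) The {\it local constant} $[E]$ of a Borel set $E$ is given by
$$
[E]^2=\max\big\{M(\sigma|_E,\nu|_E),\ M(\nu|_E,\sigma|_E)\big\}.
$$

(ii) A {\it square} is a set $[a,a+\ell)\times[b,b+\ell)$. Its {\it descendants}
are the squares obtained from it by repeated division into quarters. A {\it ring}
is either a square, or a square with one proper descendant removed.

(iii) The {\it packing numbers} of the pair $\sigma,\nu$ are
$$
a_n=a_n(\sigma,\nu)=\sup\ \min_{1\le i\le n}\,[E_i],
$$
the supremum being taken over all pairwise disjoint rings $E_1,\dots,E_n$.

Our first theorem says that the packing numbers may replace the singular values
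in every class $\gS_p$. Here and below $C$ and $c$ are positive absolute
constants, and $C_p$ depends only on $p$.

\begin{Thm}\label{thm1}
Let $0<p<\infty$, and let $\sigma,\nu$ be locally finite measures on $\C$.

$1)$ If an operator $\cC\in\gS_p$ has the Cauchy kernel, then
$\sum_n a_n^p\le C_p\|\cC\|_{\gS_p}^p$.

$2)$ If $\sum_n a_n^p<\infty$, then for every $f\in L^2(\sigma)$ the integral
\begin{equation}\label{cauchy}
(\cC f)(z)=\int_{x\ne z}\frac{f(x)\,d\sigma(x)}{x-z}
\end{equation}
converges absolutely $\nu$-a.e., and $\|\cC\|_{\gS_p}^p\le C_p\sum_n a_n^p$.
\end{Thm}

By \cite{nv}, statement 2 has no analog for $p=\infty$.

For $p\ge2$ the supremum over packings can be eliminated. Let $\cD$ be the
standard lattice of dyadic squares. For $Q\in\cD$ denote by $\ell(Q)$, $c_Q$ and
$\hat Q$ its side, center and parent, and by $\lambda Q$ the concentric square
with side $\lambda\ell(Q)$. Put $W_Q=3\hat Q\setminus3Q$ and
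$$
\Sigma_p(\sigma,\nu)=\sum_{Q\in\cD}\frac{\sigma(Q)\nu(W_Q)}{\ell(Q)^2}
\bigg(\sigma(Q)\int_{\C\setminus3Q}\frac{d\nu(z)}{|z-c_Q|^2}\bigg)^{p/2-1},
$$
where the terms with $\sigma(Q)\nu(W_Q)=0$ are omitted.

\begin{Thm}\label{thm2}
For $2\le p<\infty$ the quantities $\sum_n a_n^p$ and
$\Sigma_p(\sigma,\nu)+\Sigma_p(\nu,\sigma)$ are comparable, with constants
depending only on $p$.
\end{Thm}

We return to the embedding. Since $(\theta-\theta(0))/z\in\Kth$, the operator $J$
can be defined only if $\theta$ has radial limits $\mu$-a.e.\ on $\T$. In that
case $\mu\{\theta=\alpha\}=0$ for all but countably many $\alpha\in\T$.
Multiplication of $\theta$ by a unimodular constant does not change $\Kth$, so
there is no loss in assuming that
\begin{equation}\label{norm}
\theta\ \text{ is defined and differs from $1$ \ $\mu$-almost everywhere.}
\end{equation}

\begin{Thm}\label{thm3}
Let $0<p<\infty$, and let $\theta$ and $\mu$ satisfy $(\ref{norm})$. Let $\sigma$
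be the Clark measure of $\theta$, see $(\ref{clark})$, and let
$d\nu=|1-\theta|^2d\mu$. Then $J\in\gS_p$ if and only if
$\sum_n a_n(\sigma,\nu)^p<\infty$, and
$$
C_p^{-1}\sum_n a_n(\sigma,\nu)^p\le\|J\|_{\gS_p}^p\le
C_p\sum_n a_n(\sigma,\nu)^p.
$$
For $p\ge2$ the same holds with $\Sigma_p(\sigma,\nu)+\Sigma_p(\nu,\sigma)$ in
place of the sum.
\end{Thm}

A composition operator $f\mapsto f\circ\phi$ from $\Kth$ to $H^2$ has the same
singular values as $J$, with $\mu$ the image of the Lebesgue measure on $\T$
under $\phi$. Thus Theorem \ref{thm3} also settles, for all inner functions, the
problem on composition operators studied in \cite{almp}.

The proofs in \cite{bar,almp} rely on the level sets of $\theta$, which play no
role here. Our upper estimate is an adaptive approximation in the tradition of
Birman and Solomyak \cite{bs}. It combines the partitions into rings of Cohen,
DeVore, Petrushev and Xu \cite{cdpx} with the expansions used in the fast
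multipole method \cite{gr}. For Hardy operators on trees, singular values were
estimated by counting disjoint pieces in \cite{ehl}. In the lower estimate the
main difficulty is the range $p<1$, where passing to the diagonal blocks of an
operator may increase its quasinorm. There we use Cauchy's determinant formula,
read in the classical way as the energy of a system of dipoles.

Section 2 contains the geometric preliminaries and the lower estimate for $p>1$.
In \S3 the embedding is transferred to Clark's model. The upper estimate is
proved in \S4, and the lower estimate for $p<2$ in \S5. In \S6 we treat the
series $\Sigma_p$ and deduce the three theorems.

\bigskip

\section{Singular values, squares, and rings}

We use the following standard properties of the singular values
$s_n(X)=\inf\{\|X-Y\|:\rank Y<n\}$, see \cite{si,mc}. For orthonormal systems
$(f_i)$, $(g_i)$ one has $\sum_{i\le n}|(Xf_i,g_i)|\le\sum_{i\le n}s_i(X)$. The
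functional $\|X\|_{\gS_p}^{\min(p,1)}$ satisfies the triangle inequality. Each
$s_n(X)$ is the supremum of $s_n$ over the finite-dimensional compressions of
$X$. Hence $s_n$ and $\|\cdot\|_{\gS_p}$ are lower semicontinuous in the weak
operator topology.

The local constant $[E]$ increases with $E$. Denote by $N(t)$ the supremum of the
number of pairwise disjoint rings with $[E]>t$. Then $N(t)=\#\{n:a_n>t\}$, and so
\begin{equation}\label{count}
\sum_n a_n^p=p\int_0^\infty N(t)\,t^{p-1}dt.
\end{equation}

\begin{Lem}\label{test}
Let $F\subset D(w,r)$ and $G\subset\C\setminus D(w,2r)$ be bounded Borel sets,
and let $\lambda=\sigma(F)\int_G|z-w|^{-2}d\nu(z)>0$. Then
$$
\iint_{F\times G}\frac{d\sigma(x)\,d\nu(z)}{|x-z|^2}\ge\frac49\lambda.
$$
If $\cC$ has the Cauchy kernel, then $|(\cC f,g)|\ge\frac23\sqrt\lambda$ for some
unit vectors $f$, $g$ vanishing outside $F$ and $G$, respectively. The same is
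true with the roles of the two measures interchanged.
\end{Lem}

\beginpf
On $F\times G$ we have $x-z=(w-z)(1+u)$ with $|u|\le1/2$. Thus $|1+u|\le3/2$ and
$\re(1+u)^{-1}\ge2/3$. It remains to normalize the functions $\chi_F(x)$ and
$\chi_G(z)/(w-z)$.
\qed

\begin{Prop}\label{low1}
If $\cC$ has the Cauchy kernel, then
$a_n\le\frac3{2n}\sum_{i\le n}s_i(\cC)$.
\end{Prop}

\beginpf
Let $E_1,\dots,E_n$ be disjoint rings with $[E_i]>t$. Lemma \ref{test} gives unit
vectors $f_i$, $g_i$ vanishing outside $E_i$, with $|(\cC f_i,g_i)|\ge2t/3$. Both
systems are orthonormal.
\qed
\medskip

The shape of rings enters the lower estimates only through the next lemma.

\begin{Lem}\label{thick}
If $E$ is a ring, $w\in E$ and $0<r\le\diam E$, then the area of $E\cap D(w,r)$
is at least $r^2/12$.
\end{Lem}

\beginpf
Let $E=S\setminus S'$, where $S'$ may be empty. Take the largest descendant $P$
of $S$ with $w\in P$ and $\diam P<r$. Its area is at least $r^2/8$. Since
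$w\notin S'$, the set $S'$ either misses $P$ or is a proper descendant of $P$.
Hence $E$ contains at least three quarters of $P$.
\qed
\medskip

For fixed $x$, the sets $W_Q$ with $x\in Q\in\cD$ form a partition of
$\C\setminus\{x\}$. Call $(Q,Q')$ a {\it Whitney pair} if $Q,Q'\in\cD$,
$\ell(Q')=\ell(Q)$ and $Q'\subset W_Q$. The products $Q\times Q'$ over all Whitney
pairs form a partition of $\{(x,z):x\ne z\}$. For every such pair,
$$
Q'\cap3Q=Q\cap3Q'=\varnothing,\qquad Q\cup Q'\subset7Q,
$$
and $\ell(Q)\le|x-z|\le6\ell(Q)$ on $Q\times Q'$.

We also need a version of the three lattice theorem \cite{ln}.

\begin{Lem}\label{lat}
The squares $7Q$, $Q\in\cD$, split into $49$ classes with the following
properties. The squares of a given size in a class tile the plane, and the
quarters of a square belong to its class.
\end{Lem}

\beginpf
These are the squares $2^{-k}([0,7)^2+b)$ with $k\in\Z$, $b\in\Z^2$. Since 2 is
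invertible modulo 7, we may classify them by the element $2^{-k}b$ of
$(\Z/7\Z)^2$. Passing to a quarter replaces $(k,b)$ by $(k+1,2b+7e)$ with
$e\in\{0,1\}^2$, which does not change this element.
\qed

\begin{Ex}
{\rm Rings cannot be replaced by squares in the definition of $a_n$. Let
$\sigma=\sum_{k\ge1}4^{-k}\delta_{4^{-k}}$ and
$\nu=\sum_{k\ge1}4^{-k}\delta_{-4^{-k}}$. Every square $S$ with $[S]>0$ contains
the origin, so no two such squares are disjoint. However, for
$S_k=4^{-k}[-1,2)^2$ the rings $S_k\setminus S_{k+1}$ are disjoint and have local
constants at least $1/2$. By Proposition \ref{low1}, no compact operator has the
Cauchy kernel.}
\end{Ex}

\bigskip

\section{The embedding in Clark's model}

The Clark measure of $\theta$ is the positive measure $\sigma$ on $\T$ such that
\begin{equation}\label{clark}
\frac{1-|\theta(z)|^2}{|1-\theta(z)|^2}
=\int_\T\frac{1-|z|^2}{|\xi-z|^2}\,d\sigma(\xi),\qquad|z|<1.
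\end{equation}
At every atom of $\sigma$ the function $\theta$ has radial limit 1. Clark's
theorem \cite{clark} states that
$u\mapsto(1-\theta(z))\int u(\xi)(1-\bar\xi z)^{-1}d\sigma(\xi)$ is a unitary
operator from $L^2(\sigma)$ onto $\Kth$. Taking $u=\bar\xi f$, we see that the
same is true of
$$
(\Omega f)(z)=(1-\theta(z))\int_\T\frac{f(\xi)\,d\sigma(\xi)}{\xi-z}.
$$

\begin{Prop}\label{model}
Assume $(\ref{norm})$, and let $d\nu=|1-\theta|^2d\mu$.

$1)$ If $J$ is defined and bounded, then $(1-\theta)^{-1}J\Omega$ is an operator
from $L^2(\sigma)$ to $L^2(\nu)$ which has the Cauchy kernel and the same
singular values as $J$.

$2)$ Suppose that the integral $(\ref{cauchy})$ converges absolutely $\nu$-a.e.\
for every $f\in L^2(\sigma)$ and defines a bounded operator $\cC$. Then $J$ is
defined, and $(1-\theta)^{-1}J\Omega=\cC$.
\end{Prop}

\beginpf
By (\ref{norm}), the measures $\mu$ and $\nu$ have the same null sets, and
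division by $1-\theta$ is a unitary operator from $L^2(\mu)$ onto $L^2(\nu)$. If
$f$ vanishes outside a compact set, its Cauchy integral is continuous off that
set. This gives statement 1.

By (\ref{norm}) again, the atoms of $\sigma$ form a $\mu$-null set. Under the
assumption of statement 2 we therefore have
$\int|f(\xi)|\,|\xi-\zeta|^{-1}d\sigma(\xi)<\infty$ for $\mu$-a.e.\
$\zeta\in\T$. Since $|\xi-r\zeta|\ge|\xi-\zeta|/2$ for $0<r<1$, dominated
convergence shows that $\Omega f$ has the radial limit
$(1-\theta(\zeta))(\cC f)(\zeta)$ at $\mu$-a.e.\ $\zeta\in\T$.
\qed

\bigskip

\section{Estimates from above}

In this section $\sum a_n^p<\infty$, and kernels are identified with the integral
operators from $L^2(\sigma)$ to $L^2(\nu)$ which they define.

\begin{Prop}\label{up}
Let $\cW$ be a finite set of Whitney pairs, let $|\eps_{Q,Q'}|\le1$, and let
$$
k(x,z)=\sum_{(Q,Q')\in\cW}\eps_{Q,Q'}\frac{\chi_Q(x)\chi_{Q'}(z)}{x-z}.
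$$
Then $\|k\|_{\gS_p}^p\le C_p\sum_n a_n^p$.
\end{Prop}

Split $\cW$ according to the class of $7Q$ in Lemma \ref{lat}. A bounded set
meets at most four squares of a given class and of a given sufficiently large
size. Thus $k$ is a sum of at most 196 kernels of the same form, for each of
which {\it all the squares $7Q$ are descendants of one square $S_0=7Q_0$}, where
$Q_0\in\cD$. We assume this from now on.

For a Borel set $E$ put $k_E=k\chi_{E\times E}$. The first lemma gives the cost
of cutting $E$ along the boundary of one square.

\begin{Lem}\label{cut}
Let $S$ be a descendant of $S_0$, and let $E\subset S_0$. Then
$$
k_E-k_{E\cap S}-k_{E\setminus S}=\sum_{m\ge0}X_m,\qquad
\rank X_m\le98,\quad\|X_m\|\le98\cdot2^{-m}[E].
$$
\end{Lem}

\beginpf
By a {\it block on $E$} we mean a kernel $\alpha(x)\beta(z)/(x-z)$, where
$|\alpha|,|\beta|\le1$ and, for some $P\in\cD$, one of the functions
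$\alpha,\beta$ vanishes outside $E\cap P$ and the other outside $E\setminus3P$.
Suppose, for instance, that $\alpha$ vanishes outside $E\cap P$. For
$r=3\ell(P)/4$ we have $P\subset D(c_P,r)$ and $D(c_P,2r)\subset3P$. Therefore,
in the expansion
\begin{equation}\label{block}
\frac{\alpha(x)\beta(z)}{x-z}
=-\sum_{m\ge0}\alpha(x)(x-c_P)^m\frac{\beta(z)}{(z-c_P)^{m+1}}
\end{equation}
the $m$th term has rank at most one and norm at most $2^{-m}[E]$. It suffices to
show that the kernel in the lemma is a sum of 98 blocks on $E$.

This kernel is the restriction of $k_E$ to the pairs $(x,z)$ with exactly one
point in $S$. The square $S$ is the union of 49 squares $P\in\cD$ with side
$\ell(S)/7$. Let $(Q,Q')\in\cW$, and suppose that $Q\times Q'$ meets
$P\times(\C\setminus S)$. Then $7Q$ meets both $S$ and its complement. As both
squares descend from $S_0$, we get $7Q\supsetneq S$. Hence $\ell(Q)>\ell(P)$ and
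$Q\supset P$. So on $(E\cap P)\times(E\setminus S)$ the kernel $k$ equals
$$
\frac1{x-z}\sum_{(Q,Q')\in\cW,\ Q\supset P}\eps_{Q,Q'}\chi_{Q'}(z).
$$
The squares $Q'$ in this sum are pairwise disjoint and miss $3P$, and we obtain a
block. The same argument, with $Q'\supset P$, applies to
$(E\setminus S)\times(E\cap P)$.
\qed
\medskip

A finite family $\cF$ of proper descendants of $S_0$ divides $S_0$ into
{\it cells}. The cell of $S\in\cF\cup\{S_0\}$ is $S$ with all smaller members of
$\cF$ removed; it may be empty. Put
$$
k^{\cF}=\sum_E k_E,
$$
where $E$ runs over the cells. Any further descendant $S$ of $S_0$ splits at most
one cell, namely, that of the smallest member of $\cF\cup\{S_0\}$ containing $S$.
We regard $\cF\cup\{S_0\}$ as a tree, in which every $S\in\cF$ is joined by an
edge to the smallest member strictly containing it. Thus the edges correspond to
the squares of $\cF$.

Call a set $E$ {\it $t$-light} if $[E]\le t$ or $k_E=0$. Subsets of $t$-light
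sets are $t$-light. The following construction is modelled on \cite{cdpx}.

\begin{Lem}\label{part}
For every $t>0$ there is a family $\cF_t$ of at most $15N(t)$ squares such that
all its cells are $t$-light and all vertices of its tree have degree at most $5$.
\end{Lem}

\beginpf
Let $\delta$ be the smallest side of a square occurring in $\cW$, so that $k_S=0$
if $\ell(S)<\delta$. Let $\cT$ consist of the descendants $S$ of $S_0$, including
$S_0$, for which $\ell(S)\ge\delta$ and $[S]>t$. If $\cT$ is empty, take
$\cF_t=\varnothing$. Otherwise $\cT$ is a finite tree with root $S_0$. Its leaves
are disjoint, so there are at most $N(t)$ of them. Hence there are fewer than
$N(t)$ branching squares, i.e., squares with at least two quarters in $\cT$.

The other squares of $\cT$ form maximal chains $R_1\supset\dots\supset R_b$ of
consecutive descendants, each followed by a leaf or a branching square $R_{b+1}$.
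In such a chain put $i_0=1$. Given $i_l$, let $i_{l+1}$ be the least
$i\in(i_l,b+1]$ with $[R_{i_l}\setminus R_i]>t$, and mark the square
$R_{i_{l+1}-1}$. If there is no such $i$, stop. The rings
$R_{i_l}\setminus R_{i_{l+1}}$ arising from all the chains are pairwise disjoint.
So at most $N(t)$ squares are marked.

Call the leaves, the branching squares and the marked squares {\it special}. Let
$\cF_t$ consist of the special squares and all their quarters, with $S_0$
omitted. Then $\#\cF_t\le15N(t)$.

Consider $S\in\cF_t\cup\{S_0\}$. If $S$ is special, its cell is empty and it has
four successors in the tree of $\cF_t$. If $S\notin\cT$, it has no successors,
and its cell is the $t$-light set $S$. In the remaining case $S$ is one of the
squares $R_{i_l}$. It then has one successor, which is $R_{i_{l+1}-1}$, or
$R_{b+1}$ if the process stopped at $i_l$. Its cell has local constant at most
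$t$ by construction.
\qed
\medskip

If the cuts were made one at a time, their norms would add up. We therefore
arrange them in generations, within which the cuts act on orthogonal subspaces.

\begin{Lem}\label{gen}
The family $\cF_t$ can be split into generations $\cF_t^1,\dots,\cF_t^L$ so that
$$
\#\cF_t^l\le C\,(4/5)^{L-l}N(t),
$$
and every cell of $\cF_t^1\cup\dots\cup\cF_t^{l-1}$ is split by at most one
square of $\cF_t^l$.
\end{Lem}

\beginpf
A tree with $e\ge1$ edges and degrees at most 5 has an edge whose deletion leaves
two trees with at most $4e/5$ edges each. Indeed, take a centroid, that is, a
vertex all of whose branches have at most $(e+1)/2$ vertices. Its largest branch
has $b\ge e/5$ vertices. Deleting the edge that leads to this branch leaves trees
with $b-1$ and $e-b$ edges.

Let $F=\#\cF_t\ge1$, and let $L$ be the least integer with $(4/5)^LF<1$. At step
$l=1,\dots,L$ delete such an edge from every current component having more than
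$(4/5)^lF$ edges. Let $\cF_t^l$ consist of the corresponding squares. By
induction, after step $l$ all components have at most $(4/5)^lF$ edges, and so no
edges remain after step $L$. Moreover,
$\#\cF_t^l\le(5/4)^l\le\frac54(4/5)^{L-l}F$.

The components present before step $l$ correspond to the cells of
$\cF_t^1\cup\dots\cup\cF_t^{l-1}$. A square can split only the cell of the
component that contains its edge, and at most one edge of each component is
deleted at step $l$.
\qed
\medskip

\noindent{\bf Proof of Proposition \ref{up}.} \
Each term of $k$ is a block on $S_0$, so $k=0$ if $a_1=0$. Let $a_1>0$, and put
$$
t_j=2^{-j}a_1,\qquad\cG_0=\varnothing,\qquad
\cG_j=\cF_{t_1}\cup\dots\cup\cF_{t_j}.
$$
For every $j\ge0$ the cells of $\cG_j$ are $t_j$-light, and $k^{\cG_0}=k$. The
part of $k^{\cG_j}$ lying on one product $Q\times Q'$ is an orthogonal sum of
blocks on these cells. By (\ref{block}) its norm is at most $2t_j$. Since $\cW$
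is finite, $\|k^{\cG_j}\|\to0$, and
$$
k=\sum_{j\ge1}\big(k^{\cG_{j-1}}-k^{\cG_j}\big).
$$

Fix $j$, apply Lemma \ref{gen} with $t=t_j$, and put
$\cH_l=\cG_{j-1}\cup\cF_t^1\cup\dots\cup\cF_t^l$. The $j$th term of the series is
the sum of the differences $k^{\cH_{l-1}}-k^{\cH_l}$, $1\le l\le L$. Each cell of
$\cH_{l-1}$ is $t_{j-1}$-light and is split by at most one square of $\cF_t^l$,
and each of these squares splits at most one cell. Hence
$k^{\cH_{l-1}}-k^{\cH_l}$ is an orthogonal sum of at most $\#\cF_t^l$ nonzero
operators of the kind considered in Lemma \ref{cut}, all with $[E]\le t_{j-1}$.
Writing $h=L-l$, we arrive at a representation
\begin{equation}\label{repr}
\begin{gathered}
k=\sum_{j\ge1}\,\sum_{h\ge0}\,\sum_{m\ge0}X_{j,h,m},\\
\rank X_{j,h,m}\le C(4/5)^hN(t_j),\qquad\|X_{j,h,m}\|\le C2^{-m}t_j.
\end{gathered}
\end{equation}
All the squares used have side at least $\delta/2$, so only finitely many values
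of $h$ occur. Thus the series converges absolutely in the operator norm.

Fix $h$ and $m$. Let $Y_{h,m}=\sum_jX_{j,h,m}$ and
$n_j=\sum_{i\le j}\rank X_{i,h,m}$, $n_0=0$. For $n>n_{j-1}$ we have
$s_n(Y_{h,m})\le\sum_{i\ge j}\|X_{i,h,m}\|\le C2^{-m}t_j$. Therefore,
$$
\|Y_{h,m}\|_{\gS_p}^p\le\sum_j(n_j-n_{j-1})(C2^{-m}t_j)^p
\le C_p2^{-mp}(4/5)^h\sum_jt_j^pN(t_j).
$$
The last sum equals $\sum_n\sum_{j:\,t_j<a_n}t_j^p\le C_p\sum_na_n^p$. It remains
to sum over $h$ and $m$, using the triangle inequality for
$\|\cdot\|_{\gS_p}^{\min(p,1)}$.
\qed

\bigskip

\section{Estimates from below for $p<2$}

By a {\it dipole} we mean a pair of distinct points $(x_i,z_i)$. We write
$e_i=x_i-z_i$ and $d_i=|e_i|$. A system of dipoles is {\it separated} if
$$
\dist(\{x_i,z_i\},\{x_j,z_j\})\ge10\min(d_i,d_j),\qquad i\ne j.
$$

\begin{Lem}\label{select}
Let $E_1,\dots,E_n$ be disjoint rings, and let $(x_i,z_i)$ be dipoles with
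$x_i,z_i\in E_i$. Then at least $c_0n$ of them form a separated system, where
$c_0\in(0,1)$ is an absolute constant.
\end{Lem}

\beginpf
Select a shortest dipole, with index $i$ say. Discard all other dipoles at
distance less than $10d_i$ from it, and repeat with the remaining ones. If the
$j$th dipole is discarded at this step, then $E_j$ meets $D(x_i,11d_i)$ and
$\diam E_j\ge d_i$. By Lemma \ref{thick}, the area of $E_j\cap D(x_i,12d_i)$ is
at least $d_i^2/12$. So at most $C$ dipoles are discarded at each step.
\qed

\begin{Lem}\label{det}
For any separated system of $m$ dipoles,
$$
\bigg|\det\Big(\frac1{x_i-z_j}\Big)_{i,j=1}^m\bigg|\ge
e^{-Cm}\prod_{i=1}^m\frac1{d_i}.
$$
\end{Lem}

\beginpf
By Cauchy's formula, the left-hand side multiplied by $\prod d_i$ equals
$$
\prod_{i<j}\frac{|x_i-x_j|\,|z_i-z_j|}{|x_i-z_j|\,|x_j-z_i|}
=\prod_{i<j}|1-\rho_{ij}|,\qquad
\rho_{ij}=\frac{e_ie_j}{(x_i-z_j)(x_j-z_i)}.
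$$
We must show that $\sum_{i<j}\log|1-\rho_{ij}|\ge-Cm$.

Assume that $d_1\le\dots\le d_m$. For $i<j$ put
$r_{ij}=\dist(x_i,\{x_j,z_j\})$, so that $r_{ij}\ge10d_i$. One of the points
$x_j,z_j$ is at distance at least $d_j/2$ from $x_i$, and
$|x_j-z_i|\ge\frac9{10}|x_j-x_i|$. Hence
\begin{equation}\label{rho}
|\rho_{ij}|\le\frac{20}9\cdot\frac{d_i}{r_{ij}}\le\frac29.
\end{equation}
Call the pair $i<j$ {\it near} if $r_{ij}\le10d_j$, and {\it far} otherwise. Put
$\eta_{ij}=d_i/r_{ij}$ for near pairs and $\eta_{ij}=d_id_j^2/r_{ij}^3$ for far
pairs. We claim that
\begin{equation}\label{eta}
\sum_{j>i}\eta_{ij}\le C\qquad\text{for every }i.
\end{equation}
The number of indices $j>i$ with $d_j\ge\lambda$ and $r_{ij}\le R$ is at most
$C(1+R/\lambda)^2$, because these dipoles are at mutual distances at least
$10\lambda$. Consider the indices with $2^sd_i\le r_{ij}<2^{s+1}d_i$, where
$s\ge0$ is an integer. At most $C$ of them give near pairs, and these contribute
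at most $C2^{-s}$. For a far pair we have $2^ld_i\le d_j<2^{l+1}d_i$ with
$0\le l\le s$. For each $l$ there are at most $C4^{s-l}$ such indices, and each
contributes at most $C4^l8^{-s}$. Thus the sum in (\ref{eta}) does not exceed
$C\sum_s(s+2)2^{-s}$, which proves the claim.

In the plane the sum of $|\rho_{ij}|$ over the far pairs need not be $O(m)$, so
we have to use cancellation. Let $A$ be the area measure, and let
$$
(Bh)(\zeta)={\rm p.v.}\int\frac{h(w)\,dA(w)}{(\zeta-w)^2}
$$
be the Beurling transform. It is bounded on $L^2(A)$ and symmetric with respect
to the bilinear form $\int fg\,dA$. Put $D_i=D(x_i,d_i)$ and
$h_i=e_i\chi_{D_i}/(\pi d_i^2)$. It is well known that $Bh_j$ vanishes in $D_j$
and equals $e_j/(\zeta-x_j)^2$ outside. In particular,
$$
\|h_i\|_1=d_i,\qquad\|h_i\|_2^2=1/\pi,\qquad
\|h_j\|_\infty\le1/d_j,\qquad\|Bh_j\|_\infty\le1/d_j.
$$
Let $\beta_{ij}=\int h_i\,Bh_j\,dA$; then $\beta_{ii}=0$. We verify that, for
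$i<j$,
\begin{equation}\label{beta}
|(h_i,h_j)|\le C\eta_{ij},\qquad
\big|\log|1-\rho_{ij}|-\re\beta_{ij}\big|\le C\eta_{ij}.
\end{equation}
For a near pair, $|(h_i,h_j)|$ and $|\beta_{ij}|$ are at most
$d_i/d_j\le10\eta_{ij}$, and (\ref{rho}) takes care of the logarithm. For a far
pair the disks $D_i$, $D_j$ are disjoint. Hence $(h_i,h_j)=0$, and
$\beta_{ij}=e_ie_j/(x_i-x_j)^2$ by the mean value theorem. Therefore,
$$
\rho_{ij}=-\beta_{ij}\big(1+O(d_j/r_{ij})\big),\qquad
|\beta_{ij}|\le d_id_j/r_{ij}^2.
$$
Together with $\log|1-\rho_{ij}|=-\re\rho_{ij}+O(|\rho_{ij}|^2)$, this gives
(\ref{beta}).

Finally, let $h=\sum h_i$. By (\ref{eta}) and (\ref{beta}), $\|h\|_2^2\le Cm$ and
$$
\sum_{i<j}\log|1-\rho_{ij}|\ge\frac12\re\int h\,Bh\,dA-Cm
\ge-C\|h\|_2^2-Cm.
$$
The lemma follows.
\qed

\begin{Prop}\label{low2}
If $\cC\in\gS_2$ has the Cauchy kernel, then for all $t>0$
$$
N(t)\le C\sum_l\log\Big(1+\frac{C\,s_l(\cC)^2}{t^2}\Big).
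$$
\end{Prop}

\beginpf
The operator $\cC$ has a square-summable kernel $K$, and $K(x,z)=1/(x-z)$ a.e.\
off the diagonal. Let $Z_m$ be the $m$th elementary symmetric function of the
numbers $s_l(\cC)^2$. Substituting the Schmidt expansion of $K$ into the
determinant, we get the familiar identity
$$
Z_m=\frac1{(m!)^2}\iint\big|\det\big(K(x_i,z_j)\big)_{i,j=1}^m\big|^2
\,d\sigma^m(x)\,d\nu^m(z).
$$

Let $E_1,\dots,E_n$ be disjoint rings with $[E_i]>t$, and let
$m=\lceil c_0n\rceil$. Denote by $\Lambda_i$ the restriction of the measure
$|x-z|^{-2}d\sigma(x)\,d\nu(z)$ to $\{(x,z)\in E_i\times E_i:x\ne z\}$. Its mass
$\lambda_i$ is finite, and $\lambda_i\ge4t^2/9$ by Lemma \ref{test}. Choose
independent random dipoles $(x_i,z_i)$, $1\le i\le n$, with distributions
$\Lambda_i/\lambda_i$. For a set $I$ of $m$ indices put
$$
\Delta_I=\bigg|\det\Big(\frac1{x_i-z_j}\Big)_{i,j\in I}\bigg|^2\,
\prod_{i\in I}d_i^2.
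$$
In the integral for $Z_m$, consider the configurations having exactly one
$x$-point and one $z$-point in each $E_i$, $i\in I$. Counting the $(m!)^2$
orderings, we see that they contribute at least
$\prod_{i\in I}\lambda_i\cdot\mathbb E\Delta_I$ to $Z_m$. Different sets $I$ give
disjoint sets of configurations. Hence
$$
Z_m\ge(4t^2/9)^m\,\mathbb E\sum_{\#I=m}\Delta_I.
$$
By Lemmas \ref{select} and \ref{det}, for every outcome there is a set $I$ with
$\Delta_I\ge e^{-Cm}$. Thus $Z_m\ge(ct^2)^m$. For $y=e/(ct^2)$ we obtain
$$
\prod_l\big(1+y\,s_l(\cC)^2\big)\ge y^mZ_m\ge e^m\ge e^{c_0n},
$$
and it remains to take logarithms.
\qed

\bigskip

\section{The dyadic series and the proofs of the theorems}

For $Q\in\cD$ put
$$
w_Q=\frac{\nu(W_Q)}{\ell(Q)^2},\qquad T_Q=\sum_{R\in\cD,\ R\supseteq Q}w_R.
$$
The sets $W_R$ with $R\supseteq Q$ form a partition of $\C\setminus3Q$, and
$\ell(R)\le|z-c_Q|\le6\ell(R)$ on $W_R$. So $T_Q$ is comparable to
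$\int_{\C\setminus3Q}|z-c_Q|^{-2}d\nu(z)$. With $q=p/2$, the series
$\Sigma_p(\sigma,\nu)$ is therefore comparable to
\begin{equation}\label{ser}
\sum_Q\sigma(Q)^q\,w_Q\,T_Q^{q-1}.
\end{equation}

\begin{Prop}\label{ser1}
If $p>2$ and $\cC\in\gS_p$ has the Cauchy kernel, then
$\Sigma_p(\sigma,\nu)+\Sigma_p(\nu,\sigma)\le C_p\|\cC\|_{\gS_p}^p$.
\end{Prop}

\beginpf
By symmetry it suffices to estimate (\ref{ser}). For $j\in\Z$ let
$$
\cD_j=\{Q\in\cD:2^j<\sigma(Q)\le2^{j+1}\},\qquad
v_j=\sum_{Q\in\cD_j}w_Q\chi_Q.
$$
If $x\in Q\in\cD_j$, then $T_Q\le\sum_{i\ge0}v_{j+i}(x)$. Hence
$$
\begin{aligned}
\sum_{Q\ni x}\sigma(Q)^{q-1}w_QT_Q^{q-1}
&\le\sum_j2^{(j+1)(q-1)}\Big(\sum_{i\ge0}v_{j+i}(x)\Big)^q\\
&\le C_p\sum_j2^{j(q-1)}v_j(x)^q,
\end{aligned}
$$
where we used Minkowski's inequality in $i$ and the fact that $q>1$.

A square from $\cD_j$ cannot contain two disjoint squares from $\cD_j$.
Consequently, $\cD_j$ splits into chains $\Gamma$ of nested squares, such that
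squares from different chains are disjoint. The union of a chain has
$\sigma$-measure at most $2^{j+1}$. Put $w(\Gamma)=\sum_{Q\in\Gamma}w_Q$.
Integrating the last estimate with respect to $\sigma$, we see that (\ref{ser})
does not exceed
\begin{equation}\label{chains}
C_p\sum_j\sum_{\Gamma\subset\cD_j}\big(2^jw(\Gamma)\big)^q.
\end{equation}

To estimate (\ref{chains}) we may keep only finitely many chains and replace each
by a finite part of it. Let $P_\Gamma$ be the smallest square of $\Gamma$, and
let $G_\Gamma=\bigcup_{Q\in\Gamma}W_Q$. Since $G_\Gamma$ misses $3P_\Gamma$,
Lemma \ref{test} gives unit vectors $f_\Gamma$, $g_\Gamma$, vanishing outside
$P_\Gamma$ and $G_\Gamma$, with
$$
|(\cC f_\Gamma,g_\Gamma)|^2\ge c\,2^jw(\Gamma).
$$
The sets $P_\Gamma\times G_\Gamma\subset\bigcup_{Q\in\Gamma}Q\times W_Q$ are
pairwise disjoint, also for different $j$. Therefore, the rank-one operators
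$(\cdot,f_\Gamma)g_\Gamma$ are orthonormal in $\gS_2$. The map
$X\mapsto\big((Xf_\Gamma,g_\Gamma)\big)_\Gamma$ is thus a contraction from
$\gS_2$ to $\ell^2$, and also from $\gS_\infty$ to $\ell^\infty$. By
interpolation it is a contraction from $\gS_p$ to $\ell^p$. So (\ref{chains}) is
at most $C_p\|\cC\|_{\gS_p}^p$.
\qed

\begin{Prop}\label{ser2}
If $p>2$, then
$\sum_na_n^p\le C_p\big(\Sigma_p(\sigma,\nu)+\Sigma_p(\nu,\sigma)\big)$.
\end{Prop}

\beginpf
Assume that the right-hand side is finite. Then $T_P<\infty$ whenever
$\sigma(P)>0$, since otherwise some ancestor of $P$ would give an infinite term
in (\ref{ser}).

Suppose that $M(\sigma|_E,\nu|_E)>t^2$, and let $D(w,r)$ be a disk showing this.
Cover it by at most $C$ squares $P\in\cD$ which meet it and satisfy
$r/8<\ell(P)\le r/4$. Each $3P$ lies in $D(w,2r)$. So for one of these squares
$\sigma(P\cap E)\,T_P\ge2c_1t^2$, with an absolute constant $c_1>0$. The sum of
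$w_R$ over those $R\supseteq P$ for which $T_R\ge T_P/2$ is at least $T_P/2$. For
each of these $R$ we have $\sigma(R)T_R\ge c_1t^2$. Therefore,
$$
c_1t^2\le\sum_{R:\ \sigma(R)T_R\ge c_1t^2}\sigma(R\cap E)\,w_R.
$$
It follows that the number of disjoint sets $E$ with $M(\sigma|_E,\nu|_E)>t^2$ is
at most
$$
\frac1{c_1t^2}\sum_{R:\ \sigma(R)T_R\ge c_1t^2}\sigma(R)\,w_R.
$$
Since $p>2$, the integral of this expression against $t^{p-1}dt$ is a constant
multiple of (\ref{ser}). The sets with $M(\nu|_E,\sigma|_E)>t^2$ are treated in
the same way, and it remains to use (\ref{count}).
\qed
\medskip

\noindent{\bf Proof of Theorem \ref{thm1}.} \
For $p>1$, statement 1 follows from Proposition \ref{low1} and Hardy's
inequality. For $p<2$ it follows from Proposition \ref{low2} and (\ref{count}),
because $\int_0^\infty\log(1+Cs^2/t^2)\,t^{p-1}dt=C_ps^p$.

Now let $\sum a_n^p<\infty$. For every Whitney pair there is
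$\eps_{Q,Q'}\in\{\pm1,\pm i\}$ such that
$\re\big(\eps_{Q,Q'}\overline{(x-z)}\big)\ge\ell(Q)$ on $Q\times Q'$. Then
$$
\re\frac{\eps_{Q,Q'}}{x-z}\ge\frac1{6|x-z|}\qquad\text{on }Q\times Q'.
$$
Apply Proposition \ref{up} with these coefficients, and let $\cW$ increase to the
set of all Whitney pairs. For nonnegative $f$ and $g$ we obtain
$$
\iint_{x\ne z}\frac{f(x)g(z)}{|x-z|}\,d\sigma(x)\,d\nu(z)\le
C_p\Big(\sum_na_n^p\Big)^{1/p}\|f\|_{L^2(\sigma)}\|g\|_{L^2(\nu)}.
$$
Thus the integral (\ref{cauchy}) converges absolutely $\nu$-a.e.\ and defines a
bounded operator $\cC$. By dominated convergence, $\cC$ is the weak limit of the
operators from Proposition \ref{up} with all coefficients equal to 1. Statement 2
now follows from the lower semicontinuity of $\|\cdot\|_{\gS_p}$.
\qed
\medskip

\noindent{\bf Proof of Theorem \ref{thm2}.} \
For $p>2$, combine Propositions \ref{ser1} and \ref{ser2} with statement 2 of
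Theorem \ref{thm1}. For $p=2$, both series are comparable to
$\iint_{x\ne z}|x-z|^{-2}d\sigma\,d\nu$. This is the squared Hilbert--Schmidt
norm of the operator (\ref{cauchy}), and Theorem \ref{thm1} applies.
\qed
\medskip

\noindent{\bf Proof of Theorem \ref{thm3}.} \
If $J\in\gS_p$, the first statements of Proposition \ref{model} and Theorem
\ref{thm1} give the lower bound for $\|J\|_{\gS_p}$. If $\sum a_n^p<\infty$,
their second statements show that $J$ is defined and satisfies the upper bound.
The assertion about $p\ge2$ follows from Theorem \ref{thm2}.
\qed

\begin{Ex}
{\rm Let us see how the criterion turns into Parfenov's theorem. Let $\mu$ be a
measure on $\R$ with $\mu(\Z)=0$, and let $I_n=[n,n+1)$. By the sampling formula,
the embedding of the Paley--Wiener space of type $\pi$ into $L^2(\mu)$
corresponds to $\sigma=\sum_{n\in\Z}\delta_n$ and
$d\nu=\pi^{-2}\sin^2(\pi x)\,d\mu$. The bound
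$\sin^2(\pi x)/(x-n)^2\le C(1+|x-n|)^{-2}$ gives
$$
[E]^2\le C\sup\{\mu(I_n):I_n\cap E\ne\varnothing\}.
$$
Moreover, $[E]=0$ unless $E$ contains an integer. By Lemma \ref{thick}, at most
$C$ disjoint rings containing integers can meet one interval $I_n$. In the other
direction, the square $S=[n,n+2)\times[0,2)$ has $[S]^2\ge c\mu(I_n)$. Hence
$$
c\,\#\{n:\mu(I_n)>Ct^2\}\le N(t)\le C\,\#\{n:\mu(I_n)>ct^2\},
$$
and we recover the condition $\sum_n\mu(I_n)^{p/2}<\infty$ for all $p>0$.}
\end{Ex}

\begin{Rem}
{\rm Theorem \ref{thm3} can be carried back to the setting of \cite{abk}. Let $S$
be the shift on $H^2$, and let $\tilde S$ be its rank-one perturbation
constructed there from an inner function $\theta$ with Clark measure $\mu$. Let
$\phi$ be an inner function with unimodular radial limits $\mu$-a.e., and suppose
that the embedding $J:K_\phi\to L^2(\mu)$ is bounded. By the formula in
\cite[\S5]{abk}, the nonzero part of $\phi(\tilde S)-\phi(S)$ acts in Clark's
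model as $u\mapsto(1-\theta)J^*(\phi u)$. Thus
$\|\phi(\tilde S)-\phi(S)\|_{\gS_p}\le2\|J\|_{\gS_p}$. In \cite{abk} the
right-hand side is estimated for $\phi(z)=\exp\big(t\frac{z+1}{z-1}\big)$.
Theorem \ref{thm3} determines it, up to constants, for every such $\phi$.}
\end{Rem}

\end{document}
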